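\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aw}{aw}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\Int}{Int}

\title{Sharp width bounds for $k$-mean convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

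\begin{document}

\begin{abstract}
We prove that every smooth domain $X\subset\R^n$, $n\geq4$, with boundary mean curvature at least $n-1$ has a continuous map $R$ into an $(n-2)$-dimensional polyhedron of $\R^n$ with $|x-R(x)|+\dist(x,\partial X)\leq1$. This is the optimal constant predicted by Gromov, for maps with values in the ambient space. The same sharp inequality holds, with a $(k-1)$-dimensional target, for $k$-mean convex domains in all space forms and all $k\geq3$. We also obtain the corresponding dimension-free bound for the Uryson width under a lower bound on sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the following conjecture.

\begin{conjecture}[Gromov {\cite[Conjecture 3.2]{Gro19}}]\label{conj}
Every smooth domain $X\subset\R^n$ whose boundary has mean curvature at least $n-1$ admits a continuous self-map which has $(n-2)$-dimensional image and moves no point by more than a constant $c_n$. The best value is expected to be $c_n=1$.
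\end{conjecture}

Let $\M=\M^n_\kappa$ be the simply connected space form of curvature $\kappa=0,1,-1$. In these three cases put $\tn t=t,\ \tan t,\ \tanh t$, and let $\ct=1/\tn$, so that a sphere of radius $r$ has principal curvatures $\ct r$. When $\kappa=1$, all radii $r,r',\dots$ are assumed to be less than $\pi/2$.

A \emph{smooth domain} $X$ in a complete manifold is a closed connected subset with non-empty smooth boundary. It may be unbounded. We write $|xy|$ for the ambient distance, $d(x)=\dist(x,\partial X)$, and $H_k$ for the average of the $k$ smallest principal curvatures of $\partial X$, with the sign that is positive for balls. The hypothesis of Conjecture \ref{conj} is $H_{n-1}\geq1$.

The \emph{Uryson width} $\width_m(X)$ is the infimum, over continuous maps from $X$ to $m$-dimensional simplicial complexes, of the supremum of the diameters of the fibers. For $X\subset\M$, the \emph{Alexandrov width} $\aw_m(X)$ is the infimum of $\sup_x|xR(x)|$ over continuous maps $R$ from $X$ to polyhedra in $\M$ of dimension at most $m$. Here a polyhedron is a locally finite union of geodesic simplices. One has $\width_m\leq2\aw_m$.

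\begin{theorem}\label{thm:main}
Let $3\leq k\leq n-1$ and let $X\subset\M^n_\kappa$ be a smooth domain with $H_k\geq\ct r$. Then there are a polyhedron $P\subset\M^n_\kappa$ of dimension at most $k-1$ and a continuous map $R:X\to P$ such that
\[
 |xR(x)|+d(x)\leq r\qquad\text{for all }x\in X.
\]
The inequality can be made strict everywhere unless $X$ is a ball of radius $r$. Moreover, if $\varrho=\sup d$ is the inradius, then $\aw_{k-1}(X)\leq\ell$, where $\ell$ and $r-\varrho$ are the legs of a right triangle in $\M^2_\kappa$ with hypotenuse $r$.
\end{theorem}

Taking $\kappa=0$, $r=1$ and $k=n-1$ gives the constant $1$ in every dimension $n\geq4$. Taking $\kappa=-1$ treats the hyperbolic counterpart suggested in \cite[\S3]{Gro19}. For the Uryson width, constant curvature can be replaced by a lower curvature bound.

\begin{theorem}\label{thm:riem}
Let $N^n$ be a complete connected Riemannian manifold with sectional curvature at least $\kappa$. Let $3\leq k\leq n-1$ and let $X\subset N$ be a smooth domain with $H_k\geq\ct r$. Then for every $\epsilon>0$ there is a continuous map $F$ from $X$ to a simplicial complex of dimension at most $k-1$ such that
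\[
 |xy|+d(x)+d(y)\leq2r+\epsilon\qquad\text{whenever }F(x)=F(y).
\]
In particular $\width_{k-1}(X)\leq2r$.
\end{theorem}

No compactness, injectivity radius bound or upper curvature bound is assumed. The next example, verified in \S\ref{sec:sharp}, shows that Theorem \ref{thm:main} is optimal for every $n$ and $k$, and in $\R^n$ also for every inradius.

\begin{example}\label{ex}
A ball of radius $r$ in $\M^n_\kappa$ has $\aw_{k-1}=r$. In $\R^n$, the intersection of two balls of radius $r$ whose centers are $2(r-\varrho)$ apart is a limit of smooth domains with $H_1\geq1/r$ and inradius at most $\varrho$, for which $\aw_{k-1}$ tends to $\ell=\sqrt{2r\varrho-\varrho^2}$.
\end{example}

When $2k\leq n+1$, the constant in Theorem \ref{thm:riem} is optimal as well, since every map from $S^{n-1}$ to a $(k-1)$-dimensional complex then identifies two antipodal points; see \cite{IJ95}.

These results stop short of the literal statement of Conjecture \ref{conj} in two respects. We do not prove that $R(X)\subset X$. We also do not obtain maps to graphs, so the case $k=2$, which includes mean convex domains in $\R^3$, is not covered. Note too that all our distances are ambient distances.

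Wang and Zhu \cite{WZ21} bounded the Uryson $1$-width of three-manifolds with non-negative Ricci curvature and mean curvature at least $1$, in the intrinsic metric. Their constant is $117$, and $49$ for Euclidean domains; their proof cuts along free boundary minimal surfaces. Gromov presented Conjecture \ref{conj} as a model for his width conjecture under positive scalar curvature. A proof of the latter, with a constant that depends on $n$ and is not optimized, is given in the preprint \cite{OAI26}. Sha \cite{Sha86} and Wu \cite{Wu87} proved that a compact manifold with non-negative sectional curvature and $H_k>0$ is homotopy equivalent to a $(k-1)$-dimensional complex, without metric control. Gromov \cite[\S1]{Gro19} used the lenses of Example \ref{ex} as barriers to bound the flat discs in a mean convex domain, and he also proved a sharp filling radius bound in codimension two. We know of no published sharp upper bound for $\aw_{k-1}$ in the range of Theorem \ref{thm:main}.

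\subsection*{Challenges and ideas}
The natural retraction of $X$ follows the gradient of $d$, but we have no sharp control on the length of its trajectories. Lowering the dimension of the target one step at a time is also unsuitable, because the displacements add up. We treat Theorem \ref{thm:main} instead as a selection problem. For each $x$ we must choose a point $R(x)$ in the convex set $B(x,r-d(x))$, and the chosen points must form a set of small dimension.

The geometric input concerns the set $U_c=\{x\in X:|xc|+d(x)<r\}$ of points that may be sent to a given $c$. We show that every union of such sets has no compactly supported cohomology in degrees $\geq k$. In $\R^n$ the relevant Morse function is $|xc|^2-(r-d)^2$. Its critical points in $U_c$ lie on the cut locus, where several sheets of $\partial X$ compete. Along the cut locus there is one inner product in which the curvature inequalities of all these sheets can be added without loss. This extends the second variation argument of Frankel \cite{Fra66}, which was recently applied to unbounded mean convex domains by Ge \cite{Ge26}; see also \cite{Xue26}.

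The topological input turns this vanishing into a selection, again without loss. The obstructions lie in cohomology with coefficients in homotopy groups of wedges of $(k-1)$-spheres. A Whitehead product of length $l$ is governed by an intersection of $l$ of our sets. Each additional set costs one degree of vanishing, as in the Andreotti--Grauert theory of $q$-complete spaces. Each additional factor of the product raises the degree of the obstruction by $k-2$. So all obstructions vanish when $k\geq3$. The use of homological conditions to construct maps into simply connected complexes has a precedent in dimension theory \cite{Dra91}. For Theorem \ref{thm:riem}, where balls need not be convex, we select from a convex set of functions in place of a convex set of points.

\subsection*{Outline}
Section \ref{sec:pre} collects the comparison estimates. In Section \ref{sec:morse} we prove the vanishing theorem, and in Section \ref{sec:select} the selection theorem. Section \ref{sec:bound} combines them to prove the main results. The obstruction theory that we need is written out in Appendix \ref{sec:obs}.

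\section{Preliminaries}\label{sec:pre}

In this section and the next, $(N^n,g)$ is complete and connected with sectional curvature at least $\kappa$, and $X\subset N$ is a smooth domain with $H_k\geq\ct r$ for some $1\leq k\leq n-1$. We write $\nu$ for the inner unit normal and $\xi^2$ for $\xi\otimes\xi$. An \emph{upper support function} of $u$ at $x$ is a smooth function defined near $x$ in $N$ which equals $u$ at $x$ and is at least $u$ wherever both are defined.

\subsection{Distance to the boundary}

\begin{lemma}\label{lem:barrier}
We have $d\leq r$ on $X$. For every $r'>r$ and $x\in X$, the function $d$ has an upper support function $\delta$ at $x$ with $|\nabla\delta|\equiv1$ and
\[
 -\tr_V\nabla^2\delta>k\ct(r'-d(x))\qquad\text{for every $k$-plane }V\perp\nabla\delta(x).
\]
If $x\in\partial X$, we may take $\nabla\delta(x)=\nu$.
\end{lemma}

\begin{proof}
For $x\in\partial X$ use the signed distance. Otherwise let $\gamma$ be a shortest geodesic from a point $y\in\partial X$ to $x$. Take a small hypersurface $\Sigma$, tangent to $\partial X$ at $y$, whose shape operator at $y$ is that of $\partial X$ minus $\epsilon I$. Near $y$ it avoids $\Int X$. Since $\gamma$ is minimizing, $\Sigma$ has no focal point on $\gamma$, endpoint included. The normal coordinate $\delta$ of $\Sigma$ is therefore smooth near $\gamma$, and it supports $d$ from above at $x$.

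Let $V$ be a parallel field of $k$-planes normal to $\gamma$, and put $h=-\frac1k\tr_V\nabla^2\delta$. The Riccati equation and the Cauchy--Schwarz inequality give $h'\geq h^2+\kappa$. For small $\epsilon$ we have $h(0)>\ct r'$. Hence $h(t)>\ct(r'-t)$, and $d(x)<r'$ because $h$ stays finite. Letting $r'\to r$ gives $d\leq r$.
\end{proof}

\begin{lemma}\label{lem:rigid}
If $N=\M$ and $d(x)=r$ for some $x$, then $X=\overline B(x,r)$.
\end{lemma}

\begin{proof}
The sphere $\partial B(x,r)$ touches $\partial X$ from inside, and $H_{n-1}\geq H_k\geq\ct r$. By the strong maximum principle the contact set is open in the sphere. It is also closed, so the sphere lies in $\partial X$.
\end{proof}

\subsection{Admissible functions}
Put $\phi(t)=\int_0^t\tn$. Thus $\phi(t)=t^2/2,\ -\log\cos t,\ \log\cosh t$ for $\kappa=0,1,-1$. When $\kappa=1$ we set $\phi=+\infty$ on $[\pi/2,\pi]$. We have $\phi''=1+\kappa(\phi')^2$. In $\M$, the function $\psi=\phi(|\cdot c|)$ is smooth where it is finite, and
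\begin{equation}\label{eq:model}
 \nabla^2\psi=g+\kappa\,d\psi^2 .
\end{equation}

\begin{definition}
A continuous function $\psi:N\to[0,\infty]$ is \emph{admissible} if $\{\psi\leq\phi(r)\}$ is compact and the following holds. For every $x$ with $\psi(x)<\phi(r)$ and every $\epsilon>0$, there is an upper support function $p$ of $\psi$ at $x$ such that, at $x$,
\[
 |dp|\leq\tn\big(\phi^{-1}(\psi)\big),\qquad \nabla^2p\leq(1+\epsilon)g+\kappa\,dp^2 .
\]
\end{definition}

Admissibility is preserved by taking finite minima and by adding non-negative constants.

Let $\md t=t^2/2,\ 1-\cos t,\ \cosh t-1$ for $\kappa=0,1,-1$. Denote by $Z_0$ the set of finite convex combinations $h=\sum\mu_i\md(|\cdot c_i|)$ with $c_i\in N$, and put $\rho_h=\md^{-1}\circ h$. Recall that if $\kappa=1$, then $N$ has diameter at most $\pi$ and all its triangles have perimeter at most $2\pi$.

\begin{lemma}\label{lem:Z}
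For $h\in Z_0$ and $x,y\in N$,
\begin{equation}\label{eq:tri}
 |\rho_h(x)-\rho_h(y)|\leq|xy|\leq\rho_h(x)+\rho_h(y).
\end{equation}
Moreover $\phi(\rho_h)$ is admissible.
\end{lemma}

\begin{proof}
Draw comparison triangles $\bar x\bar y\bar c_i$ on a common base in $\M^2_\kappa\subset\M^3_\kappa$. There is a point $\bar c\in\M^3_\kappa$ with $\md|z\bar c|=\sum\mu_i\md|z\bar c_i|$ for all $z\in\M^2_\kappa$. For $\kappa=0$ it lies over the barycenter, at height equal to the standard deviation. For $\kappa=\pm1$, take the vector $\sum\mu_i\bar c_i$ in the linear model and add an orthogonal component that brings it back to the quadric. Now \eqref{eq:tri} is the triangle inequality for $\bar x,\bar y,\bar c$. It shows that $\{\rho_h\leq r\}$ is compact.

By Hessian comparison, each $\md(|\cdot c_i|)$ has at any point upper support functions $q$ with
\[
 |dq|\leq\sqrt{2q-\kappa q^2},\qquad\nabla^2q\leq(1-\kappa q+\epsilon)g
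\]
at that point. The first bound is concave in $q$ and the second is affine, so both pass to convex combinations. Finally, $\phi(\rho_h)$ equals $h$ if $\kappa=0$ and $-\kappa^{-1}\log(1-\kappa h)$ otherwise. The corresponding function $p$ of $q$ satisfies
\[
 dp=\frac{dq}{1-\kappa q},\qquad \nabla^2p=\frac{\nabla^2q}{1-\kappa q}+\kappa\,dp^2,
\]
which gives the required bounds.
\end{proof}

\subsection{Approximation by finite minima}
The next lemma is the usual device of Richberg \cite{Ric68}. An \emph{open condition} is an open subset of the bundle of triples $(x,\xi,A)$, where $x\in X$, $\xi\in T_x^*N$, and $A$ is a symmetric bilinear form on $T_xN$. A smooth function $v$ satisfies it at $x$ if $(x,dv,\nabla^2v)$ belongs to it.

\begin{lemma}\label{lem:finite}
Let $u$ be continuous on a compact set $K\subset X$. Suppose that at each $x\in K$ it has an upper support function satisfying a given open condition at $x$. Then for every $\epsilon>0$ there are finitely many $u_j\in C^\infty(N)$ such that $u-\epsilon<\min_ju_j<u$ on $K$, and every $u_j$ attaining the minimum at a point of $K$ satisfies the condition at that point.
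\end{lemma}

\begin{proof}
Fix $x\in K$ and add $|\cdot x|^4$ to the support function. On a small closed ball about $x$, the result satisfies the condition at all points of $K$ and exceeds $u$ away from $x$. Subtract a constant in $(0,\epsilon)$ so small that the function still exceeds $u$ on the outer half of the ball. On that outer half, interpolate to a constant larger than $\max_Ku$. We obtain $u_x\in C^\infty(N)$ with $u_x(x)<u(x)$ and $u_x>u-\epsilon$ on $K$, which satisfies the condition wherever $u_x\leq u$. Finitely many of the sets $\{u_x<u\}$ cover $K$.
\end{proof}

\section{A vanishing theorem}\label{sec:morse}

From now on, $H^*$ is sheaf cohomology, $H_c^*$ is cohomology with compact supports, and $G$ is an arbitrary abelian group. We refer to \cite{God58,Bre97} for their standard properties.

\begin{proposition}\label{prop:vanish}
For any family $\{\psi_\alpha\}$ of admissible functions, the open subset
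\[
 U=\bigcup_\alpha\big\{x\in X:\psi_\alpha(x)<\phi(r-d(x))\big\}
\]
of $X$ satisfies $H_c^i(U;G)=0$ for all $i\geq k$.
\end{proposition}

\begin{proof}
Every class in $H_c^i(U;G)$ comes from a relatively compact open subset of $U$. It is therefore enough to show that each compact $C\subset U$ lies in an open set $U'\subset U$ with $H^i_c(U';G)=0$ for $i\geq k$. Finitely many of the given sets cover $C$, so we may replace the family by one admissible function $\psi$, a finite minimum.

\medskip
\noindent\textbf{Step I:} \emph{Choice of constants.}

Let $f=\psi-\phi(r-d)$ on $X$. Choose $\epsilon>0$ with $f<-4\epsilon$ on $C$, and let $K=\{f\leq-\epsilon\}$. This is a compact subset of $U$, so there is $\theta\in(0,1)$ with
\[
 \tn(\phi^{-1}(\psi))<\theta\tn(r-d)\qquad\text{on }K.
\]
Choose $r<r''<r'$ such that $\phi(r'-t)-\phi(r-t)<\epsilon/4$ for $t\in[0,r]$. Then choose $\sigma>0$ such that $\tn(r'-t)\geq(1+\sigma)\tn(r''-t)$ for $t\in[0,r]$. Put $b=\tn(r'-d)$, a positive continuous function on $X$.

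\medskip
\noindent\textbf{Step II:} \emph{Both terms of $f$ are close to finite minima of smooth functions.}

For a smooth function $v$, write $A_v=-\nabla^2v-g-\kappa\,dv^2$. Consider the following conditions at a point $x\in X$:
\begin{enumerate}
\item[(a)] on every $k$-plane $V\subset T_xN$ with $\big|dv|_V\big|\leq\theta b$, the trace of $A_v$ with respect to the inner product $g-b^{-2}dv^2$ is greater than $k\sigma$;
\item[(b)] if $x\in\partial X$, then $dv(\nu)>\theta b$.
\end{enumerate}
They are open, because the Grassmannian is compact and $\partial X$ is closed.

Let $\delta$ be given by Lemma \ref{lem:barrier} at $x\in K$, applied with $r''$. Then $v=-\phi(r'-\delta)$ is an upper support function of $-\phi(r'-d)$ at $x$. At $x$ we have $dv=b\,d\delta$, which gives (b), and
\[
 A_v=-b\nabla^2\delta-(g-d\delta^2),\qquad g-b^{-2}dv^2=g-d\delta^2 .
\]
Both forms are pulled back from $\nabla\delta^\perp$ by the orthogonal projection. If $V$ is as in (a), this projection maps $V$ isomorphically onto a $k$-plane $V'$, since $\theta<1$. So the trace in (a) equals
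\[
 -b\tr_{V'}\nabla^2\delta-k>kb\ct(r''-d)-k\geq k\sigma .
\]

Lemma \ref{lem:finite} now gives smooth functions $v_j$ whose minimum is within $\epsilon/4$ of $-\phi(r'-d)$ on $K$, such that at each point of $K$ the minimizing ones satisfy (a) and (b). Applied to $\psi$, it gives smooth functions $p_i$ whose minimum is within $\epsilon/4$ of $\psi$ on $K$, such that the minimizing ones satisfy
\begin{equation}\label{eq:p}
 |dp_i|<\theta b,\qquad \nabla^2p_i<\big(1+\sigma(1-\theta^2)\big)g+\kappa\,dp_i^2 .
\end{equation}

\medskip
\noindent\textbf{Step III:} \emph{Smoothing.}

For $\beta>0$ put
\[
 f_\beta=-\frac1\beta\log\sum_ie^{-\beta p_i}-\frac1\beta\log\sum_je^{-\beta v_j}.
\]
For large $\beta$ we have $|f_\beta-f|<\epsilon$ on $K$. Let $\mu_i$ and $\lambda_j$ be the probability weights proportional to $e^{-\beta p_i}$ and $e^{-\beta v_j}$. Put $\xi_1=\sum\mu_idp_i$ and $\xi_2=\sum\lambda_jdv_j$. Then $df_\beta=\xi_1+\xi_2$ and
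\begin{equation}\label{eq:hess}
\begin{aligned}
 \nabla^2f_\beta&=\sum\mu_i\nabla^2p_i+\sum\lambda_j\nabla^2v_j-\beta Q,\\
 Q&=\sum\mu_i(dp_i-\xi_1)^2+\sum\lambda_j(dv_j-\xi_2)^2\geq0 .
\end{aligned}
\end{equation}

\begin{claim}\label{claim}
For large $\beta$, we have $df_\beta(\nu)>0$ on $K\cap\partial X$, and at a critical point of $f_\beta$ in $K$ the Hessian is not positive semidefinite on any $k$-plane.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
Suppose that one of the assertions fails at points $x_\beta$ along a sequence $\beta\to\infty$. We may assume that $x_\beta\to x\in K$ and that the weights converge. We keep the notation $\mu_i,\lambda_j$ for their limits. Only functions attaining the respective minimum at $x$ have positive limit weight.

If the first assertion fails, then $\sum\mu_idp_i(\nu)+\sum\lambda_jdv_j(\nu)\leq0$ at $x$. This contradicts (b) and \eqref{eq:p}.

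If the second fails, we may also assume that the offending planes $V_\beta$ converge to a $k$-plane $V$. By \eqref{eq:hess}, $Q=O(1/\beta)$ on $V_\beta$. Also $\xi_1+\xi_2=0$ at $x_\beta$. Hence there is a single covector $\xi$ on $V$ such that
\[
 dp_i|_V=\xi\quad\text{if }\mu_i>0,\qquad dv_j|_V=-\xi\quad\text{if }\lambda_j>0 .
\]
By \eqref{eq:p}, $|\xi|<\theta b$. So $\hat g=g-b^{-2}\xi^2\geq(1-\theta^2)g$ is an inner product on $V$, and it is the inner product in (a) for \emph{every} $j$ with $\lambda_j>0$. Discard $-\beta Q$ in \eqref{eq:hess}, pass to the limit, and use \eqref{eq:p}. On $V$ we obtain
\[
 0\leq\sum\mu_i\nabla^2p_i+\sum\lambda_j\nabla^2v_j\leq\sigma\hat g-\sum\lambda_jA_{v_j}.
\]
By (a), the right side has negative trace with respect to $\hat g$. This is a contradiction.
\end{proof}

\noindent\textbf{Step IV:} \emph{Morse theory.}

Fix a large $\beta$. The conclusions of Claim \ref{claim} and the bound $|f_\beta-f|<\epsilon$ on $K$ survive $C^2$-small perturbations. They therefore hold for some Morse function $\tilde f$. Choose $t\in(-3\epsilon,-2\epsilon)$ regular for both $\tilde f$ and $\tilde f|_{\partial X}$. Put
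\[
 W=K\cap\{\tilde f\leq t\},\qquad W_1=K\cap\{\tilde f=t\},\qquad U'=W\setminus W_1 .
\]
The set $W$ misses $\{f=-\epsilon\}$. So $W$ is a compact manifold with corners, $U'$ is open in $X$, and $C\subset U'\subset U$.

Along $W\cap\partial X$ the gradient of $\tilde f$ points into $X$, so the upward gradient flow can leave $W$ only through $W_1$. At each critical point the Hessian has at most $k-1$ positive eigenvalues. Morse theory for $-\tilde f$ shows that, up to homotopy, $W$ is obtained from $W_1$ by attaching cells of dimension at most $k-1$. Thus $H_c^i(U';G)=H^i(W,W_1;G)=0$ for $i\geq k$.
\end{proof}

\begin{remark}
Let $N=\R^n$ and $B=B(c,r)$. Extend $d$ by zero outside $X$, and suppose $d(c)<r$. The set $\{|\cdot c|+d<r\}$ is star-shaped about $c$. By duality and excision, Proposition \ref{prop:vanish} for $\psi=\phi(|\cdot c|)$ gives $\widetilde H_j(B\setminus\Int X)=0$ for $j<n-k$. For $k=n-1$ this says that $B\setminus\Int X$ is connected. It is a relative of the two-piece property of Ros \cite{Ros95} and of the Frankel property in hemispheres \cite{Ass20,NZ24}.
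\end{remark}

\section{Selections of small dimension}\label{sec:select}

This section is purely topological. Let $X$ be an $n$-manifold with boundary. Let $Z$ be a locally compact, $\sigma$-compact metrizable space with a distinguished family of subsets, called \emph{convex}. We assume that this family is closed under intersections and that its non-empty members are contractible. Given an open set $\mc R\subset X\times Z$, write
\[
 B_x=\{z\in Z:(x,z)\in\mc R\},\qquad U_D=\{x\in X:B_x\cap D\neq\emptyset\}\quad(D\subset Z).
\]
Fix an integer $m\geq2$ and consider the following assumptions:
\begin{enumerate}
\item[(A)] each $B_x$ is non-empty and convex;
\item[(B)] if $C\subset X$ and $D\subset Z$ are relatively compact, then so are $\bigcup_{x\in C}B_x$ and $U_D$;
\item[(C)] $H_c^i(U_D;G)=0$ for all $i>m$, all $G$, and all relatively compact open $D\subset Z$.
\end{enumerate}

\begin{proposition}\label{prop:select}
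Assume \textup{(A)--(C)}. Let $\{D_v\}$ be a locally finite cover of $Z$ by relatively compact convex open sets, and let $L$ be its nerve. Then there is a continuous map $F$ from $X$ to the $m$-skeleton $L^{(m)}$ such that $B_x\cap D_v\neq\emptyset$ for every vertex $v$ of the smallest simplex containing $F(x)$.
\end{proposition}

\subsection{Sheaves associated with the cover}
For a simplex $\tau$ of $L$, put $D_\tau=\bigcap_{v\in\tau}D_v$ and $U_\tau=U_{D_\tau}$. By (B), the $U_\tau$ form a locally finite family of relatively compact open sets. For $B\subset Z$, let $L(B)$ be the subcomplex of all $\tau$ with $D_\tau\cap B\neq\emptyset$. If $B$ is non-empty, convex and relatively compact, then $L(B)$ is finite, and it is contractible by the nerve theorem. Put $L_x=L(B_x)$, so that $\tau\in L_x$ exactly when $x\in U_\tau$.

For a non-empty open set $W\subset X$, let $B_W=\bigcap_{x\in W}B_x$. Call $W$ \emph{small} if $B_W\neq\emptyset$. The contractible complex $L(B_W)$ grows as $W$ shrinks. Since $\mc R$ is open and $L_x$ is finite, $L(B_W)=L_x$ for all sufficiently small neighborhoods $W$ of $x$.

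Let $\Phi$ be a functor from the finite contractible subcomplexes of $L$, ordered by inclusion, to abelian groups. It defines a presheaf on $X$, with value $\Phi(L(B_W))$ on small sets $W$ and value $0$ on all other open sets. We denote the associated sheaf by $\widetilde\Phi$. Its stalk at $x$ is $\Phi(L_x)$. In particular, $\Phi\mapsto\widetilde\Phi$ is exact and preserves direct sums.

If $K$ is contractible, then $K^{(m)}$ is $(m-1)$-connected, hence simply connected. So $K\mapsto\pi_j(K^{(m)})$ is such a functor for each $j\geq2$. Let $\Pi_j$ be its sheaf. The following lemma is proved in Appendix \ref{sec:obs}.

\begin{lemma}\label{lem:obs}
If $H^{j+1}(X;\Pi_j)=0$ for all $j\geq2$, then there is a continuous map $F:X\to L^{(m)}$ with $F(x)\in L_x^{(m)}$ for all $x$.
\end{lemma}

\subsection{Vanishing of the obstructions}

\begin{lemma}\label{lem:MV}
Let $V_1,\dots,V_l$ be sets of the form $U_D$, with $D$ open and relatively compact. Then $H_c^i(V_1\cap\dots\cap V_l;G)=0$ for $i\geq m+l$.
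\end{lemma}

\begin{proof}
The case $l=1$ is (C). For $l\geq2$, put $V=V_1\cap\dots\cap V_{l-2}$, $V'=V\cap V_{l-1}$ and $V''=V\cap V_l$. Since $U_D\cup U_{D'}=U_{D\cup D'}$, each of $V'$, $V''$ and $V'\cup V''$ is an intersection of $l-1$ sets of the same form. The lemma follows by induction from the exact sequence
\[
 H_c^{i-1}(V'\cup V'')\to H_c^i(V'\cap V'')\to H_c^i(V')\oplus H_c^i(V'').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:select}]
Fix $j\geq2$. By Lemma \ref{lem:obs}, it suffices to show that $H^{j+1}(X;\Pi_j)=0$.

\medskip
\noindent\textbf{Step I:} \emph{A resolution of $\Pi_j$.}

Homotopy classes of maps between finite wedges of $m$-spheres correspond bijectively to homomorphisms of their $m$-th homology groups. So there is a functor $T$, in general not additive, that assigns to a finitely generated free abelian group $A$ the group $\pi_j$ of a wedge of $m$-spheres with $H_m=A$. For a finite contractible complex $K$, the skeleton $K^{(m)}$ is homotopy equivalent to such a wedge. Hence, naturally in $K$,
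\[
 \pi_j(K^{(m)})=T(Z_m(K)),
\]
where $Z_m(K)$ is the group of simplicial $m$-cycles.

The simplicial chain groups form a free resolution
\[
 \cdots\to C_{m+2}(K)\to C_{m+1}(K)\to Z_m(K)\to0 .
\]
As $Z_m(K)$ is free, the augmentation is a chain homotopy equivalence. Let $\Gamma_\bullet(K)$ be the simplicial abelian group that corresponds to the complex $C_{m+1+\bullet}(K)$ under the Dold--Kan correspondence:
\[
 \Gamma_p(K)=\bigoplus_{[p]\twoheadrightarrow[q]}C_{m+1+q}(K).
\]
This correspondence takes chain homotopies to simplicial homotopies, and any functor applied degreewise preserves simplicial homotopies; see \cite{DP61}. Therefore $T(\Gamma_\bullet(K))$ is simplicially homotopy equivalent to the constant simplicial group $T(Z_m(K))$. The alternating sums of the face maps give an exact sequence
\[
 \cdots\to T(\Gamma_1(K))\to T(\Gamma_0(K))\to\pi_j(K^{(m)})\to0 .
\]
Its maps are natural in $K$. Passing to sheaves, we obtain an exact sequence
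\begin{equation}\label{eq:res}
 \cdots\to\mc T_1\to\mc T_0\to\Pi_j\to0 .
\end{equation}

\medskip
\noindent\textbf{Step II:} \emph{$H^i(X;\mc T_p)=0$ for all $p\geq0$ and $i\geq j+1$.}

Orient the simplices of $L$. The group $\Gamma_p(K)$ has a basis of \emph{letters}, which are pairs consisting of a surjection $[p]\twoheadrightarrow[q]$ and an $(m+1+q)$-simplex of $K$. An inclusion of complexes induces an inclusion of bases. Fix a system of basic products in all the letters of $L$. Those that involve only letters of $K$ form a system of basic products for $K$. Hilton's theorem \cite{Hil55} states that the corresponding iterated Whitehead products induce an isomorphism
\[
 T(\Gamma_p(K))\cong\bigoplus_wG_w,\qquad G_w=\pi_j\big(S^{\,l(w)(m-1)+1}\big).
\]
Here $w$ runs over the basic products in the letters of $K$, and $l(w)$ is the length of $w$. The isomorphism is compatible with inclusions of complexes.

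Let $V_w$ be the intersection of the sets $U_\tau$ over the simplices $\tau$ that occur in $w$. Then $\mc T_p$ is the direct sum, over all $w$, of the constant sheaves $G_w$ on $V_w$ extended by zero. If $G_w\neq0$, then $l(w)(m-1)+1\leq j$. Thus the non-zero summands form a locally finite family with compact supports, and
\[
 H^i(X;\mc T_p)=\prod_wH_c^i(V_w;G_w).
\]
Suppose that $G_w\neq0$ and $i\geq j+1$, and write $l=l(w)$. Since $m\geq2$,
\[
 i\geq l(m-1)+2=m+l+(l-1)(m-2)\geq m+l .
\]
So every factor vanishes by Lemma \ref{lem:MV}.

\medskip
\noindent\textbf{Step III:} \emph{Dimension shifting.}

Split \eqref{eq:res} into short exact sequences $0\to\mc K_{p+1}\to\mc T_p\to\mc K_p\to0$, where $\mc K_0=\Pi_j$. By Step II there are injections
\[
 H^{j+1}(X;\Pi_j)\hookrightarrow H^{j+2}(X;\mc K_1)\hookrightarrow H^{j+3}(X;\mc K_2)\hookrightarrow\cdots .
\]
On an $n$-manifold, sheaf cohomology vanishes in degrees above $n$. Hence $H^{j+1}(X;\Pi_j)=0$.
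\end{proof}

\section{Upper bounds for the widths}\label{sec:bound}

We now apply Proposition \ref{prop:select} with $m=k-1$. This is the only place where $k\geq3$ is needed.

\subsection{Space forms}

\begin{lemma}\label{lem:main}
Let $X$ be as in Theorem \ref{thm:main}. Let $a\geq0$ be a constant with $a<\phi(r-d(x))$ for all $x\in X$. Then there is a continuous map $R$ from $X$ to a polyhedron in $\M$ of dimension at most $k-1$ such that
\[
 \phi(|xR(x)|)<\phi(r-d(x))-a\qquad\text{for all }x\in X.
\]
\end{lemma}

\begin{proof}
Take $Z=\M$ with geodesic convexity. On the sphere we require convex sets to lie in open hemispheres. Choose a smooth function $\eta>0$ on $\M$ with
\[
 \eta<\phi(r-d)-a\ \text{ on }X,\qquad|\nabla^2\eta|<(\cosh r)^{-2}\ \text{ on }\M .
\]
For example, take $\sum\epsilon_i\chi_i$, where $\{\chi_i\}$ is a locally finite partition of unity with compact supports and the $\epsilon_i>0$ are small enough. Define
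\[
 \mc R=\big\{(x,c):\phi(|xc|)+a+\eta(c)<\phi(r-d(x))\big\}.
\]
Then $x\in B_x\subset B(x,r)$. By \eqref{eq:model}, the function $c\mapsto\phi(|xc|)+\eta(c)$ is convex on $B(x,r)$. This gives (A) and (B). For each fixed $c$, the function $\phi(|\cdot c|)+a+\eta(c)$ is admissible, so (C) follows from Proposition \ref{prop:vanish}.

Fix $r_1>r$. Choose a locally finite cover of $\M$ by balls $D_v=B(c_v,\epsilon_v)$ with
\[
 \epsilon_v<r_1-r,\qquad\epsilon_v\tn r_1<\inf_{D_v}\eta .
\]
Let $F:X\to L^{(k-1)}$ be given by Proposition \ref{prop:select}. Define $\iota:L^{(k-1)}\to\M$ by sending $v$ to $c_v$ and extending linearly over each simplex. For $\kappa=\pm1$, extend linearly in the linear model and then project radially to $\M$. Each simplex is mapped onto the convex hull of at most $k$ points, so the image of $\iota$ is a polyhedron of dimension at most $k-1$. Put $R=\iota\circ F$.

Let $v$ be a vertex of the smallest simplex containing $F(x)$, and pick $c\in B_x\cap D_v$. The segment from $c$ to $c_v$ lies in $B(x,r_1)$, where $\phi(|x\cdot|)$ has gradient at most $\tn r_1$. Hence
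\[
 \phi(|xc_v|)<\phi(|xc|)+\eta(c)<\phi(r-d(x))-a .
\]
So all these points $c_v$ lie in the ball $\{\phi(|x\cdot|)<\phi(r-d(x))-a\}$. This ball is convex, and therefore it contains $R(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $d=r$ somewhere, then $X$ is a ball of radius $r$ by Lemma \ref{lem:rigid}, and we map it to its center. Otherwise $d<r$ everywhere, and Lemma \ref{lem:main} with $a=0$ gives $|xR(x)|<r-d(x)$.

The Pythagorean theorem in $\M^2_\kappa$ reads $\phi(\ell)+\phi(r-\varrho)=\phi(r)$. If $\varrho=r$, then $\ell=r$ and the bound on $\aw_{k-1}$ is already proved. If $\varrho<r$, apply Lemma \ref{lem:main} and let $a$ increase to $\phi(r-\varrho)$.
\end{proof}

\subsection{Lower bounds on sectional curvature}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
After increasing $r$ slightly, we may assume that $d<r$ on $X$. Let $Z$ be the closure of $Z_0$ in $C(N)$, for the topology of uniform convergence on compact sets, with linear convexity. The inequalities \eqref{eq:tri} hold for all $h\in Z$. Fix $o\in N$. By \eqref{eq:tri} and the Arzel\`a--Ascoli theorem, the sets $\{h\in Z:h(o)\leq t\}$ are compact. So $Z$ is locally compact and $\sigma$-compact. Define
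\[
 \mc R=\big\{(x,h):h(x)<\md(r-d(x))\big\}=\big\{(x,h):\rho_h(x)+d(x)<r\big\}.
\]
The set $B_x$ is convex and contains $\md(|\cdot x|)$, which gives (A). Condition (B) follows from \eqref{eq:tri}. If $D\subset Z$ is open, then $U_D=U_{D\cap Z_0}$, because $Z_0$ is dense and each $B_x$ is open. So (C) follows from Lemma \ref{lem:Z} and Proposition \ref{prop:vanish}.

By (B), each $h_0\in Z$ has arbitrarily small relatively compact convex open neighborhoods $D$ such that $|\rho_h-\rho_{h_0}|<\epsilon/2$ on $U_D$ for all $h\in D$. Choose a locally finite cover by such neighborhoods $D_v$ of points $h_v$, and let $F$ be given by Proposition \ref{prop:select}.

If $F(x)=F(y)$, then $x,y\in U_{D_v}$ for a common vertex $v$. Thus $\rho_{h_v}<r-d+\epsilon/2$ at both points. By \eqref{eq:tri},
\[
 |xy|\leq\rho_{h_v}(x)+\rho_{h_v}(y)<2r-d(x)-d(y)+\epsilon .\qedhere
\]
\end{proof}

\subsection{Optimality}\label{sec:sharp}

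\begin{lemma}\label{lem:lower}
If $X\subset\M$ contains a closed totally geodesic $k$-disc $\Delta$ of radius $s\leq r$, then $\aw_{k-1}(X)\geq s$.
\end{lemma}

\begin{proof}
Suppose that $R$ maps $\Delta$ into a polyhedron of dimension at most $k-1$ and moves each point by less than $s$. Let $o$ be the center of $\Delta$, and let $\pi$ be $\exp_o^{-1}$ followed by the orthogonal projection to $T_o\Delta$. For $x\in\partial\Delta$, the ball $B(x,s)$ lies on one side of the totally geodesic hypersurface through $o$ perpendicular to $ox$. Hence $\langle\pi(R(x)),\pi(x)\rangle>0$ on $\partial\Delta$. By degree theory, $\pi(R(\Delta))$ contains a neighborhood of the origin. This is impossible, since a smooth image of a $(k-1)$-dimensional polyhedron has measure zero in $T_o\Delta$.
\end{proof}

\begin{proof}[Verification of Example \ref{ex}]
The statement about balls follows from Lemma \ref{lem:lower}. For the lens, let $|c_1-c_2|=2(r-\varrho)$. For large $\beta$ put
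\[
 u_\beta(x)=\frac1\beta\log\big(e^{\beta|x-c_1|^2}+e^{\beta|x-c_2|^2}\big),\qquad X_\beta=\{u_\beta\leq r^2\}.
\]
The domains $X_\beta$ lie in the lens and converge to it, and the lens has inradius $\varrho$. On $X_\beta$ we have $\nabla^2u_\beta\geq2g$ and $|\nabla u_\beta|\leq2r$. So all principal curvatures of $\partial X_\beta$ are at least $1/r$. The hyperplane bisecting $c_1c_2$ meets $X_\beta$ in a disc of radius $(2r\varrho-\varrho^2-\beta^{-1}\log2)^{1/2}$. Lemma \ref{lem:lower} and Theorem \ref{thm:main} now give $\aw_{k-1}(X_\beta)\to\ell$.
\end{proof}

\appendix

\section{Obstruction theory on nerves}\label{sec:obs}

We give the classical obstruction argument in \v Cech form. It requires no regularity of the sets $U_\tau$.

\begin{proof}[Proof of Lemma \ref{lem:obs}]
For a small open set $W$, put $E_W=L(B_W)^{(m)}$. These complexes are non-empty and simply connected, and they grow as $W$ shrinks. The sheaf $\Pi_j$ is generated by the presheaf $W\mapsto\pi_j(E_W)$. On a paracompact space, the \v Cech cohomology of a presheaf agrees with the cohomology of the sheaf it generates \cite[II.5.10]{God58}. So this presheaf has no \v Cech cohomology in degree $j+1$.

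Consider locally finite covers of $X$ by small open sets. They are cofinal among all open covers. Let $\mc N$ be the nerve of such a cover. For a simplex $\alpha$ of $\mc N$, let $W_\alpha$ be the corresponding intersection. Call a map $h:\mc N^{(j)}\to L^{(m)}$ \emph{carried} if $h(\alpha)\subset E_{W_\alpha}$ for every simplex $\alpha$ of dimension at most $j$. Since the $E_W$ are simply connected, there is a carried map on $\mc N^{(2)}$.

Suppose that $h$ is a carried map on $\mc N^{(j)}$, with $j\geq2$. For an oriented $(j+1)$-simplex $\alpha$, put
\[
 o_h(\alpha)=[h|_{\partial\alpha}]\in\pi_j(E_{W_\alpha}).
\]
By the homotopy addition theorem, $o_h$ is an alternating \v Cech cocycle. If $p:\mc N'\to\mc N$ is the simplicial map of a refinement, then $h\circ p$ is carried and $o_{h\circ p}=p^*o_h$. After refining, we may therefore assume that $o_h$ is the coboundary of a cochain $e$. Alter $h$ in the interior of each $j$-simplex $\alpha$ by the class $-e(\alpha)\in\pi_j(E_{W_\alpha})$. The new map is carried and has zero obstruction, so it extends to a carried map on $\mc N^{(j+1)}$.

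After finitely many steps we have a carried map on the $n$-skeleton of some nerve. Since $\dim X=n$, one more refinement gives a nerve $\mc N$ of dimension at most $n$ and a carried map $h$ on all of $\mc N$. A subordinate partition of unity maps each $x\in X$ into a simplex $\alpha$ of $\mc N$ with $x\in W_\alpha$. Its composition $F$ with $h$ satisfies $F(x)\in E_{W_\alpha}\subset L_x^{(m)}$.
\end{proof}

\end{document}
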